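\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathsf T}
\def\e{{\mathbf{\,e}}}
\def\va{\mathbf a}
\def\vh{\mathbf h}
\def\vu{\mathbf u}
\def\vx{\mathbf x}
\def\vz{\mathbf z}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cJ{\mathcal J}
\def\cO{\mathcal O}
\def\cU{\mathcal U}

\begin{document}

\title[Local mean value estimates]{A short proof of local mean value estimates for Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the upper bounds of J.~Brandes, C.~Chen and I.~E.~Shparlinski for the mean values of weighted Weyl sums over a small box. Its only input is Vinogradov's mean value theorem. A second, independent argument gives a sharp form of their bound for low moments. It also proves their conjecture for arbitrary weights, and hence that of C.~Demeter and B.~Langowski.
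\end{abstract}

\subjclass[2020]{Primary: 11L15; Secondary: 11L07, 11D45}
\keywords{Weyl sum, mean value theorem, small box, decoupling}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
The moments of a Weyl sum over the whole torus are well understood, through the work of Bourgain, Demeter and Guth~\cite{BDG} and Wooley~\cite{Wool1,Wool2}. A finer question is how much of such a moment can come from one small box. Brandes, Chen and Shparlinski~\cite{BCS} gave upper bounds for this contribution in every degree and for all bounded weights. Their proof rests on a subconvexity theorem of Wooley~\cite{Wool3} for inhomogeneous Vinogradov systems.

We show that these bounds reduce to estimates for three even moments, each of which follows in a few lines from the mean value theorem. The complete proof is in Sections~\ref{sec:inhom} and~\ref{sec:proof}. Sections~\ref{sec:dec} and~\ref{sec:sharp}, which it does not need, give stronger results by a different method.

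\subsection{Set-up}
Let $\T_d=(\R/\Z)^d$, $\e(z)=\exp(2\pi i z)$ and $s(d)=d(d+1)/2$. For complex weights $\va=(a_n)_{n=1}^N$ and $0<\delta\le1$, put
$$
S_d(\vx;\va,N)=\sum_{n=1}^N a_n\e(x_1n+\ldots+x_dn^d)
$$
and
$$
I_{s,d}(\delta;\va,N)=\int_{[0,\delta]^d}|S_d(\vx;\va,N)|^{2s}\,d\vx .
$$
We take $d\ge2$ and often abbreviate this integral to $I_s$. Moving the box only multiplies the weights by numbers of modulus one, so all upper bounds below hold for every translate of it.

We use Vinogradov's mean value theorem~\cite{BDG,Wool2} in the following form. For every integer $r\ge1$,
\begin{equation}\label{eq:MVT}
\int_{\T_r}|S_r(\vx;\va,N)|^{2s}\,d\vx\le\|\va\|_2^{2s}N^{o(1)}\qquad(0<s\le s(r)).
\end{equation}

\subsection{Notation}
The constants implied by $O$, $\ll$ and $\gg$ may depend on $d$, on $s$ and on an arbitrarily small $\eps>0$. We write $U\le VN^{o(1)}$ if $U\ll VN^\eps$ for every $\eps>0$, uniformly in $\delta$ and $\va$. The symbol $\|\cdot\|_p$ denotes the $\ell^p$-norm of a sequence or the $L^p$-norm of a function, and $\{\alpha\}$ is the fractional part of $\alpha$. Results of~\cite{BCS} are numbered as in its arXiv version.

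\section{What is known and what has been conjectured}

\subsection{State of the art}
The main upper bounds of~\cite{BCS} are its Theorems~3.1 and~3.2, which we state together.

\begin{theorem}[Brandes--Chen--Shparlinski~\cite{BCS}]\label{thm:BCS}
Let $\|\va\|_\infty\le1$.
\begin{enumerate}
\item Let $0<s\le s(d)/2$. If $N^{-k-1}<\delta\le N^{-k}$ for an integer $1\le k<d$, then
$$
I_s\le\delta^{(d+k)/2}N^{s+s(k)/2+o(1)}.
$$
For larger boxes,
$$
I_s\le\begin{cases}
\delta^{d/2}N^{s+o(1)}&\text{if }N^{-1}<\delta<N^{-1/d},\\
N^{s-1/2+o(1)}&\text{if }N^{-1/d}<\delta<N^{-1/(2d-1)},\\
\delta^{d-1/2}N^{s+o(1)}&\text{if }N^{-1/(2d-1)}<\delta<1.
\end{cases}
$$
\item Let $s$ be an integer with $s(d)/2<s<s(d)$, and let $\delta\ge N^{-1}$. Then
$$
I_s\le N^{s+o(1)}\biggl(\delta^{d-1}+\sum_{j=1}^{d-1}
\min\Bigl\{\delta^{j-1}\bigl(N^{-1/2}+N^{-\eta_j}\bigr),\,
\delta^{(d+j-1)/2}N^{s-s(d)/2}\Bigr\}\biggr),
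$$
where $\eta_j=(s(d)-s)(d-j+1)/(d+j+1)$.
\end{enumerate}
\end{theorem}

The exponents $\eta_j$ come from~\cite[Theorem~1.3]{Wool3}, which sharpens a theorem of Brandes and Hughes~\cite{BrHu}. For the related problem in which only $x_d$ is restricted, sharp bounds in all degrees $d\ge4$ have recently been given by Jeong and Oh~\cite{JO}. We use none of these results.

\subsection{Previous conjectures}
For $0\le\alpha\le d$, let
$$
\sigma_d(\alpha)=\frac{\alpha(2d-\alpha+1)-\{\alpha\}(1-\{\alpha\})}{2}.
$$
This function is continuous, is linear between consecutive integers, and satisfies
\begin{equation}\label{eq:sigma}
\sigma_d(d-j)=s(d)-s(j)\qquad(j=0,\ldots,d).
\end{equation}
It is predicted in~\cite[Conjecture~2.4]{BCS} that
\begin{equation}\label{eq:conj}
I_{s,d}(\delta;\va,N)\le\delta^{d-\alpha}\|\va\|_2^{2s}\bigl(1+N^{s-\sigma_d(\alpha)}\bigr)N^{o(1)}.
\end{equation}
The case $\alpha=(d-1)/2$ is an earlier conjecture of Demeter and Langowski~\cite[Conjecture~1.3]{DeLa}, who proved it for $d=2,3$ and obtained related bounds for $d=4,5$.

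\section{Main results}

\subsection{Bounds on mean values with bounded weights}
We prove Theorem~\ref{thm:BCS} in the following form, in which $s$ is real and $\delta$ is not divided into ranges.

\begin{theorem}\label{thm:main}
Let $\|\va\|_\infty\le1$, $0<\delta\le1$ and $k\in\{0,\ldots,d\}$. Then
\begin{align}
I_s&\le\delta^{(d+k)/2}N^{s+s(k)/2+o(1)}&&(0<s\le s(d)/2),\label{eq:A}\\
I_s&\le\bigl(\delta^{d-1/2}+N^{-1/2}\bigr)N^{s+o(1)}&&(0<s\le\lceil s(d)/2\rceil),\label{eq:B}\\
I_s&\le\bigl(\delta^{d-1}+N^{-1/2}\bigr)N^{s+o(1)}&&(0<s\le s(d)-1).\label{eq:C}
\end{align}
\end{theorem}

\subsection{Sharp bounds}
If we allow the decoupling theorem behind~\eqref{eq:MVT}, the three ranges of larger boxes in Theorem~\ref{thm:BCS}(1) merge into one.

\begin{theorem}\label{thm:sharp}
Let $d\ge3$, $\|\va\|_\infty\le1$, $0<s\le s(d-1)$ and $N^{-1}\le\delta\le1$. Then
$$
I_{s,d}(\delta;\va,N)\le\delta^dN^{s+o(1)}.
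$$
\end{theorem}

Since $s(d-1)\ge s(d)/2$ for $d\ge3$, this gives a second proof for those three ranges in these degrees. The same argument settles the conjectures above.

\begin{theorem}\label{thm:conj}
The bound~\eqref{eq:conj} holds for all $d\ge2$, $\alpha\in[0,d]$, $s>0$, $0<\delta\le1$ and all complex weights $\va$.
\end{theorem}

\subsection{Discussion and comparison with earlier proofs}
The proof in~\cite{BCS} passes to inhomogeneous systems and sorts them by the first nonzero entry of the right-hand side. It bounds each class in two ways, one being Wooley's theorem, and then compares the results range by range.

Our proof of Theorem~\ref{thm:BCS}(1) keeps only the first of these steps. Lemma~\ref{lem:Cauchy}, a single use of Cauchy's inequality, replaces both of the bounds. There is no need for the exponents $\eta_j$, for the mean value theorem in lower degrees, or for the higher moments of auxiliary sums in~\cite{BrHu,Wool3}. The lemma also reaches the exponent $\lceil s(d)/2\rceil$. Thus it covers all real $s\le s(d)/2$ even when $s(d)$ is odd, whereas the argument in~\cite{BCS} is written for integers $s$.

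Several ideas here are borrowed. The shift in Lemma~\ref{lem:shift} is that of Brandes and Hughes~\cite{BrHu}, and goes back to Wooley~\cite[Lemma~10.1]{Wool0}. Brandes and Hughes also remark that Plancherel's theorem gives some cancellation in the resulting sum. Integrating first over the variables on which the modulus of that sum does not depend is the idea of~\cite[Lemma~3.1]{Wool3}. Our proof of~\eqref{eq:C} is a shortened form of Wooley's argument. We need it for just one value of $s$, and with a weaker saving that matches the number of right-hand sides. This removes the case distinctions.

The proof of Theorems~\ref{thm:sharp} and~\ref{thm:conj} uses no shifts. It alternates between decoupling and introducing a new variable of integration, in the spirit of the arguments of Bourgain~\cite{Bour} and Demeter~\cite{Dem} for curves in $\R^4$; see also~\cite{DeLa}. We are not aware of an earlier proof of these two theorems.

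\section{Passage to inhomogeneous systems}\label{sec:inhom}

In this section and the next, $\|\va\|_\infty\le1$. By H\"older's inequality, for $0<s\le t$,
\begin{equation}\label{eq:descent}
I_t\le K\delta^dN^{t+o(1)}\quad\Longrightarrow\quad I_s\le K^{s/t}\delta^dN^{s+o(1)}.
\end{equation}
It is therefore enough to treat one integer exponent for each bound.

For an integer $s\ge1$ and $\vh\in\Z^d$, let $J_s(\vh;N)$ count the integer solutions of
\begin{equation}\label{eq:system}
\sum_{i=1}^s\bigl(n_i^j-n_{s+i}^j\bigr)=h_j\qquad(j=1,\ldots,d)
\end{equation}
with $1\le n_1,\ldots,n_{2s}\le N$. Orthogonality and~\eqref{eq:MVT} give
\begin{equation}\label{eq:triv}
J_s(\vh;N)\le J_s(\mathbf 0;N)\le N^{s+o(1)}\qquad(s\le s(d)).
\end{equation}
Write $S(\vx)=S_d(\vx;\mathbf 1,2N)$. For a finite set $\cH\subseteq\Z^d$, orthogonality also gives
\begin{equation}\label{eq:orth}
\sum_{\vh\in\cH}J_s(\vh;2N)=\int_{\T_d}|S|^{2s}G_\cH\,d\vx,
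\qquad G_\cH(\vx)=\sum_{\vh\in\cH}\e(-\vh\cdot\vx).
\end{equation}

Let $\cU=\Z^d\cap[-\delta^{-1},\delta^{-1}]^d$. The following lemma is standard; compare~\cite[Lemma~3.8]{CKMS}.

\begin{lemma}\label{lem:Fejer}
For every integer $s\ge1$ we have $I_s\ll\delta^d\sum_{\vh\in\cU}J_s(\vh;N)$.
\end{lemma}

\begin{proof}
The nonnegative function $\varphi(t)=t^{-2}\sin^2(\pi t/2)$ is at least $1$ on $[0,1]$. Its Fourier transform is bounded and supported in $[-1/2,1/2]$. Majorise the indicator function of the box by $\prod_j\varphi(x_j/\delta)$, expand the $2s$-th power and integrate over $\R^d$.
\end{proof}

We call $\vh$ \emph{axial} if $h_1=\ldots=h_{d-1}=0$. There are $O(\delta^{-1})$ axial vectors in $\cU$, including $\mathbf 0$. To treat the others, define $\vh(y)\in\Z^d$ by
$$
h_j(y)=\sum_{i=1}^j\binom jih_iy^{j-i}\qquad(j=1,\ldots,d),
$$
and put $\cO(\vh)=\{\vh(1),\ldots,\vh(N)\}$.

\begin{lemma}\label{lem:shift}
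Let $h_\ell$ be the first nonzero coordinate of $\vh$, and suppose that $\ell<d$. Then $\cO(\vh)$ consists of $N$ distinct vectors which agree in their first $\ell$ coordinates, and
$$
NJ_s(\vh;N)\le\sum_{\vh'\in\cO(\vh)}J_s(\vh';2N).
$$
\end{lemma}

\begin{proof}
The polynomial $h_j(y)$ is constant for $j\le\ell$ and has degree exactly $j-\ell$ for $j>\ell$. In particular, $h_{\ell+1}(y)$ determines $y$. Adding $y\in\{1,\ldots,N\}$ to every variable in~\eqref{eq:system} shows that $J_s(\vh;N)\le J_s(\vh(y);2N)$. Now sum over $y$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:BCS}}\label{sec:proof}

\subsection{Proof of~\eqref{eq:A}}
The system~\eqref{eq:system} has no solutions unless $h_j\ll N^j$ for all $j\le k$. Hence the sum in Lemma~\ref{lem:Fejer} has $O(K)$ nonzero terms, where $K=\delta^{k-d}N^{s(k)}\ge1$. By~\eqref{eq:triv},
$$
I_{s(d)}\le K\delta^dN^{s(d)+o(1)}.
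$$
For $s\le s(d)/2$, it follows from~\eqref{eq:descent} that $I_s\le K^{1/2}\delta^dN^{s+o(1)}$, which is~\eqref{eq:A}.

\subsection{Proof of~\eqref{eq:B}}
Put $m=\lceil s(d)/2\rceil$.

\begin{lemma}\label{lem:Cauchy}
If all vectors of a finite set $\cH\subseteq\Z^d$ have the same first coordinate, then
$$
\sum_{\vh\in\cH}J_m(\vh;2N)\le(\#\cH)^{1/2}N^{m+o(1)}.
$$
\end{lemma}

\begin{proof}
By~\eqref{eq:orth} and Cauchy's inequality, the square of the sum is at most
$$
\int_{\T_d}|S|^{2(2m-1)}\,d\vx\cdot\int_{\T_d}|S|^2|G_\cH|^2\,d\vx .
$$
As $2m-1\le s(d)$, the first integral is at most $N^{2m-1+o(1)}$. Since $|G_\cH|$ does not depend on $x_1$, Parseval's identity in $x_1$ and then in the other variables shows that the second equals $2N\#\cH$.
\end{proof}

By Lemma~\ref{lem:Cauchy}, the axial vectors together contribute at most $\delta^{-1/2}N^{m+o(1)}$ to the sum in Lemma~\ref{lem:Fejer}. For any other $\vh$, we apply Lemma~\ref{lem:Cauchy} to $\cO(\vh)$, and Lemma~\ref{lem:shift} gives $J_m(\vh;N)\le N^{m-1/2+o(1)}$. Thus
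$$
I_m\le\bigl(\delta^{-1/2}+\delta^{-d}N^{-1/2}\bigr)\delta^dN^{m+o(1)}.
$$
The factor in brackets is at least $1$, so~\eqref{eq:descent} yields~\eqref{eq:B}.

\subsection{Proof of~\eqref{eq:C}}
By~\eqref{eq:descent}, we may take $s=s(d)-1$. The axial vectors contribute at most $\delta^{-1}N^{s+o(1)}$ to the sum in Lemma~\ref{lem:Fejer}, by~\eqref{eq:triv}.

Let $\vh$ and $\ell$ be as in Lemma~\ref{lem:shift}. Put $G=G_{\cO(\vh)}$, $r=d-\ell$ and
$$
p=s(d)-s(\ell)=(\ell+1)+\ldots+d\le rd .
$$
By Lemma~\ref{lem:shift}, \eqref{eq:orth} and H\"older's inequality,
$$
NJ_s(\vh;N)\le\biggl(\int_{\T_d}|S|^{2s(d)}d\vx\biggr)^{1-1/p}
\biggl(\int_{\T_d}|S|^{2s(\ell)}|G|^pd\vx\biggr)^{1/p}
\le N^{s+o(1)}\|G\|_p .
$$
In the second integral we have applied~\eqref{eq:MVT} in the variables $x_1,\ldots,x_\ell$, on which $|G|$ does not depend, absorbing the other variables into the weights.

The nonconstant coordinates of $\vh(y)$ have degrees $1,\ldots,r$. Hence $\int|G|^{2s(r)}$ counts the solutions of the homogeneous Vinogradov system of degree $r$ in $2s(r)$ variables, and is at most $N^{s(r)+o(1)}$. As $|G|\le N$ and $2s(r)\le rd$, we get
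$$
\|G\|_p\le\|G\|_{rd}\le N^{1-s(r)/(rd)+o(1)}=N^{1-(r+1)/(2d)+o(1)}.
$$
There are $O(\delta^{-r-1})$ vectors in $\cU$ with this value of $\ell$, so they contribute at most
$$
\bigl(\delta^{-d}N^{-1/2}\bigr)^{(r+1)/d}N^{s+o(1)}\le\bigl(1+\delta^{-d}N^{-1/2}\bigr)N^{s+o(1)}.
$$
Lemma~\ref{lem:Fejer} now gives~\eqref{eq:C}, and Theorem~\ref{thm:main} is proved.

\subsection{Proof of Theorem~\ref{thm:BCS}}
In part~(1), the bounds for $\delta<N^{-1/d}$ are instances of~\eqref{eq:A}, with $k=0$ when $\delta>N^{-1}$. The other two follow from~\eqref{eq:B}, whose terms are equal at $\delta=N^{-1/(2d-1)}$.

For part~(2), the bound~\eqref{eq:A} with $k=0$ gives
$$
I_s\le N^{2s-s(d)}I_{s(d)/2}\le\delta^{d/2}N^{2s-s(d)/2+o(1)}.
$$
Together with~\eqref{eq:C}, this shows that
$$
I_s\le N^{s+o(1)}\bigl(\delta^{d-1}+\min\{N^{-1/2},\,\delta^{d/2}N^{s-s(d)/2}\}\bigr).
$$
So part~(2) holds even if only the term $j=1$ of the sum is kept.

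\section{Approach via decoupling}\label{sec:dec}

Let $\cE$ be a set of $r$ positive integers, and let $\gamma(t)=(t^j)_{j\in\cE}$. By the Vandermonde formula, the determinant of $\gamma'(t),\ldots,\gamma^{(r)}(t)$ is a nonzero constant times a power of $t$. It is therefore bounded away from zero on $[1,2]$. The decoupling theorem of~\cite{BDG}, in the version for nondegenerate curves in~\cite[Lemma~3.6]{GLYZ}, gives the following.

\begin{lemma}\label{lem:dec}
Let $\rho\le1$ be a power of $2$, and partition $[1,2)$ into half-open intervals $\cJ$ of length $\rho$. Let $f_\cJ$ be Schwartz functions on $\R^r$ such that $\widehat{f_\cJ}$ is supported within distance $O(\rho^r)$ of $\gamma(\cJ)$. Then
$$
\Bigl\|\sum_\cJ f_\cJ\Bigr\|_{2s(r)}^2\ll\rho^{-\eps}\sum_\cJ\|f_\cJ\|_{2s(r)}^2 .
$$
\end{lemma}

Theorems~\ref{thm:sharp} and~\ref{thm:conj} both follow from the next estimate. Its proof trades the exponents $k+1,k+2,\ldots$ for $1,2,\ldots$, one at a time.

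\begin{prop}\label{prop:block}
Let $d=k+r$ with integers $k\ge0$ and $r\ge1$. Suppose that $X\ge1$, that $\va$ is supported on $[X,2X)$, and that $X^{-k}\le\delta\le1$. Then, uniformly in $x_1,\ldots,x_k$,
$$
\int_{[0,\delta]^r}\Bigl|\sum_na_n\e(x_1n+\ldots+x_dn^d)\Bigr|^{2s(r)}dx_{k+1}\ldots dx_d
\ll\delta^rX^\eps\|\va\|_2^{2s(r)}.
$$
\end{prop}

\begin{proof}
The case $k=0$ is~\eqref{eq:MVT}, and the claim is trivial for bounded $X$. So let $k\ge1$ and let $X$ be large. After changing the weights, we may assume that $x_1=\ldots=x_k=0$.

Put $s=s(r)$, and let $c>0$ be small in terms of $d$. Fix a Schwartz function $\psi$ with $|\psi|\ge1$ on $[0,1]$ and with $\widehat\psi$ supported in $[-c/(2s),c/(2s)]$. Then the Fourier transform of $w=|\psi|^{2s}$ is supported in $[-c,c]$. For $1\le\ell\le r$, let
$$
\cE_\ell=\{1,\ldots,\ell-1\}\cup\{k+\ell,\ldots,d\},\qquad
L_{\ell,j}=\begin{cases}X^r&\text{if }j<\ell,\\ \delta&\text{if }j\ge k+\ell.\end{cases}
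$$
Thus $\#\cE_\ell=r$ and
\begin{equation}\label{eq:scale}
L_{\ell,j}X^j\ge X^\ell\qquad(j\in\cE_\ell).
\end{equation}
Define
$$
M_\ell(\va)=\int_{\R^r}\Bigl|\sum_na_n\e\Bigl(\sum_{j\in\cE_\ell}L_{\ell,j}u_jn^j\Bigr)\Bigr|^{2s}\prod_{j\in\cE_\ell}w(u_j)\,d\vu .
$$
The integral to be estimated is at most $\delta^rM_1(\va)$. We prove by downward induction on $\ell$ that, for all $\eps>0$ and all $\va$ supported on $[X,2X)$,
\begin{equation}\label{eq:claim}
M_\ell(\va)\ll X^\eps\|\va\|_2^{2s}.
\end{equation}

Let $\gamma(t)=(t^j)_{j\in\cE_\ell}$, and let $\rho$ be the largest power of $2$ not exceeding $X^{-\ell/r}$. Substitute $z_j=L_{\ell,j}X^ju_j$. By~\eqref{eq:scale}, Lemma~\ref{lem:dec} applies to the functions
$$
f_\cJ(\vz)=\sum_{n/X\in\cJ}a_n\e\bigl(\vz\cdot\gamma(n/X)\bigr)\prod_{j\in\cE_\ell}\psi\Bigl(\frac{z_j}{L_{\ell,j}X^j}\Bigr).
$$
It gives
$$
M_\ell(\va)^{1/s}\ll X^\eps\sum_\cJ M_\ell(\va_\cJ)^{1/s},
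$$
where $\va_\cJ$ is the restriction of $\va$ to those $n$ with $n/X\in\cJ$. It therefore suffices to prove~\eqref{eq:claim} when $\va=\va_\cJ$ for a single $\cJ$. If $\ell=r$, then $\va_\cJ$ has at most one nonzero term, and we are done.

Now let $\ell<r$. With $\vh$ defined by~\eqref{eq:system}, we have
\begin{equation}\label{eq:expand}
M_\ell(\va)=\sum_{n_1,\ldots,n_{2s}}\ \prod_{i=1}^sa_{n_i}\overline{a_{n_{s+i}}}\prod_{j\in\cE_\ell}\widehat w(-L_{\ell,j}h_j).
\end{equation}
By~\eqref{eq:scale}, every nonzero term has $|h_j|X^{-j}\le cX^{-\ell}$ for all $j\in\cE_\ell$. Since $\gamma$ is nondegenerate, we can match the Taylor expansion of $t^\ell$ to order $r$ at a point of $\cJ$. This gives coefficients $b_j\ll1$ such that
$$
t^\ell=b_0+\sum_{j\in\cE_\ell}b_jt^j+O(\rho^{r+1})\qquad(t\in\cJ).
$$
Evaluate this at the points $n_i/X$ and add, with the signs in~\eqref{eq:system}. The constant $b_0$ cancels, and we obtain
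$$
h_\ell\ll X^\ell\bigl(cX^{-\ell}+\rho^{r+1}\bigr)\le c+X^{-\ell/r},
$$
with an implied constant depending only on $d$. As $h_\ell$ is an integer, it vanishes.

We may therefore insert the factor $\widehat w(-X^rh_\ell)/\widehat w(0)$ into~\eqref{eq:expand} without changing the sum. This amounts to integrating over a new variable $u_\ell$. Since $\cE_\ell\cup\{\ell\}=\cE_{\ell+1}\cup\{k+\ell\}$, we find that
$$
M_\ell(\va)=\frac1{\widehat w(0)}\int_\R M_{\ell+1}\Bigl(\bigl(a_n\e(\delta un^{k+\ell})\bigr)_n\Bigr)w(u)\,du .
$$
The induction hypothesis now gives~\eqref{eq:claim}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:sharp} and~\ref{thm:conj}}\label{sec:sharp}

In both proofs, at the cost of a power of $\log N$, we may assume that $\va$ is supported on $[X,2X)$, where $1\le X\le N$ is a power of $2$.

\subsection{Proof of Theorem~\ref{thm:sharp}}
By~\eqref{eq:descent}, we may take $s=s(d-1)$, so that $s\ge d$. Enlarge the side of the box to $\max\{\delta,X^{-1}\}$ and apply Proposition~\ref{prop:block} with $k=1$. Since $\delta\ge N^{-1}$, we obtain
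$$
I_s\ll(\delta^d+X^{-d})X^{s+\eps}\le(\delta^d+N^{-d})N^{s+\eps}\ll\delta^dN^{s+\eps}.
$$

\subsection{Proof of Theorem~\ref{thm:conj}}
Normalise so that $\|\va\|_2=1$. The Weyl sum is then at most $X^{1/2}$ in modulus. By this bound, H\"older's inequality and~\eqref{eq:sigma}, it suffices to prove that
\begin{equation}\label{eq:goal}
I_s\ll\delta^jX^\eps\qquad\text{for }s=s(d)-s(j),\quad j=0,\ldots,d.
\end{equation}
If $\delta\le X^{-d}$, this follows from $I_s\le\delta^dX^s$ and $s\le d(d-j)$.

Otherwise, write $\delta=X^{-k-\tau}$ with $k\in\{0,\ldots,d-1\}$ and $0\le\tau<1$, and put $r=d-k$. Then
$$
I_{s(r-1)}\ll\delta^dX^\eps\qquad\text{and}\qquad
I_{s(r)}\ll\delta^kX^{-kr+\eps}=\delta^dX^{\tau r+\eps}.
$$
The first bound is trivial if $r=1$, and otherwise follows from Proposition~\ref{prop:block} with $k+1$ in place of $k$. The second follows from the proposition after enlarging the last $r$ sides of the box to $X^{-k}$.

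Note that $s(r)-s(r-1)=r$. We use H\"older's inequality if $s\le s(r)$, and the pointwise bound if $s>s(r)$. In every case,
$$
I_s\ll\delta^dX^{(1-\tau)\beta_k+\tau\beta_{k+1}+\eps},\qquad\beta_i=\max\{0,\,s-s(d-i)\}.
$$
For integers $0\le i\le d$ we have
$$
i(d-j)-\bigl(s-s(d-i)\bigr)=\tfrac12(i-j)(i-j-1)\ge0,
$$
so $\beta_i\le i(d-j)$. Hence $I_s\ll\delta^dX^{(k+\tau)(d-j)+\eps}=\delta^jX^\eps$, which is~\eqref{eq:goal}.

\section{Further comments}

The exponents in Theorems~\ref{thm:sharp} and~\ref{thm:conj} are limited by the peak at the origin, which is the example used in~\cite{BCS}. For $\va=\mathbf 1$, the Weyl sum has modulus $\gg N$ whenever $0\le x_j\le N^{-j}/(8d)$ for all $j$. Therefore
$$
I_{s,d}(N^{-k};\mathbf 1,N)\gg N^{2s-k^2-s(d)+s(k)}\qquad(k=0,\ldots,d).
$$
The case $k=1$ shows that Theorem~\ref{thm:sharp} fails for $s>s(d-1)$. With $k=\lceil d-\alpha\rceil$, we see that the bound $I_s\le\delta^{d-\alpha}N^{s+o(1)}$ can hold at $\delta=N^{-k}$ only if
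$$
s\le s(d)-s(k)+k(k-d+\alpha)=\sigma_d(\alpha).
$$
This recovers~\cite[Theorem~2.3]{BCS}, and Theorem~\ref{thm:conj} shows that the inequality there is an equality.

For $d\ge3$, Theorem~\ref{thm:sharp} and~\eqref{eq:A} also give the conclusion of~\cite[Theorem~3.5(1)]{BCS} without the hypothesis made there on inhomogeneous systems. The separate estimates for unweighted sums in~\cite[Theorems~3.7--3.10]{BCS} rest on other methods and are not treated here.

\end{document}
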